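# Strong approximation for Markoff triples modulo every prime and every integer not divisible by 4

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Baragar and of Bourgain, Gamburd and Sarnak that the Markoff graph modulo $p$ is connected for every prime $p$. We then show that every primitive solution of $x^2+y^2+z^2\equiv 3xyz \pmod n$ is the reduction of a Markoff triple if and only if $4\nmid n$. The main step attaches to each solution modulo $p$, Galois-equivariantly, a root of a Lamé spectral polynomial in characteristic $p$, and shows that this polynomial is irreducible.

## 1. Introduction

A *Markoff triple* is a solution in positive integers of
$$x^2+y^2+z^2=3xyz. \tag{1}$$
Let $\Gamma$ be the group generated by the coordinate permutations and the Vieta involutions $R_1,R_2,R_3$, where $R_1(x,y,z)=(3yz-x,y,z)$. Markoff proved that the Markoff triples form the $\Gamma$-orbit of $(1,1,1)$. Let $\mathcal M(n)$ be the set of solutions of (1) modulo $n$ that are nonzero modulo every prime factor of $n$.

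**Theorem A.** *For every prime $p$, the group $\Gamma$ acts transitively on $\mathcal M(p)$.*

This was conjectured by Baragar [Ba] and by Bourgain, Gamburd and Sarnak [BGS]. It is Conjecture 1.1 of [KSV].

**Theorem B.** *The group $\Gamma$ acts transitively on $\mathcal M(n)$ if and only if $4\nmid n$. Equivalently, every element of $\mathcal M(n)$ is the reduction of a Markoff triple if and only if $4\nmid n$.*

The permutations fix $(1,1,1)$ and normalise $\langle R_1,R_2,R_3\rangle$. So both theorems also hold for the Vieta involutions alone.

### Previous results

Bourgain, Gamburd and Sarnak [BGS] showed that one orbit contains all but $p^{o(1)}$ points of $\mathcal M(p)$. Konyagin, Makarychev, Shparlinski and Vyugin [KMSV] improved this bound to $\exp((\log p)^{2/3+o(1)})$, and [KSV] conditionally to $(\log p)^{O(1)}$.

Chen [C1] proved that for $p\ge5$ every orbit has size divisible by $p$. Martin [M1] later gave a short proof. Together with [BGS], this gives transitivity for all sufficiently large $p$. Explicitly, transitivity was known

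* for $p>3.45\cdot10^{392}$, by Eddy, Fuchs, Litman, Martin and Tripeny [EFLMT];
* for $p<10^6$, by a computation of Brown [Br];
* when $24504480\nmid p^2-1$, by Martin [M2].

Analogues for generalised Markoff surfaces and large $p$ are in [KN, C2, Ji]. We do not treat those surfaces.

For composite moduli, Meiri and Puder [MP] proved transitivity for squarefree $n$ whose prime factors satisfy a primitivity hypothesis. Among primes $p\equiv3\pmod4$, they verified this hypothesis for a set of density one. Jang [Ja] lifted transitivity from $p\geq 5$ to powers of $p$, for $\Gamma$ enlarged by the sign changes.

### Method

Following Chen [C1], we view solutions modulo $p$ as $\mathrm{SL}_2(\mathbb F_p)$-covers of a generic elliptic curve. Up to signs there are $pd$ solutions, where $d=(p\pm3)/4$. We determine the stable reduction of each cover at $p$ and read off a solution of Lamé's equation of index $(p-1)/2$. Its eigenvalue is a root of a polynomial of degree exactly $d$, which we prove irreducible. So every orbit has size divisible by $d$, as well as by $p$, and there is only one orbit.

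We use the theory of stable reduction due to Raynaud, Henrio and Wewers. Several other ideas have precedents.

* Bouw and Wewers [BW1, BW2] related this theory to second-order differential equations.
* Proposition 5 is a characteristic $p$ analogue of a theorem of Eremenko, Gabrielov, Mondello and Panov [EGMP], who also use the differential $dz/u^2$. It is related to Mochizuki's smoothness theorem for nilpotent admissible indigenous bundles [Mo].
* Proposition 6 is the wildly branched counterpart of an inseparability criterion of Chen [C2].

## 2. Triples, covers and the Galois action

Unless stated otherwise, $p\ge5$. Put
$$m=\frac{p-1}2,\qquad \varepsilon=(-1)^m,\qquad d=\frac{p+3\varepsilon}4,\qquad G=\mathrm{SL}_2(\mathbb F_p).$$
Multiplication by $3$ identifies $\mathcal M(p)$ with the set $X$ of nonzero solutions in $\mathbb F_p^3$ of
$$x^2+y^2+z^2=xyz. \tag{2}$$
Counting points on the conics $x=\text{const}$ gives the classical formula $|X|=p^2+3\varepsilon p$.

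The group $\mathfrak V\cong(\mathbb Z/2)^2$ of even sign changes acts freely on $X$ and is normalised by $\Gamma$. Put $Y=X/\mathfrak V$. Then
$$|Y|=pd.$$

Let $T\in\Gamma$ be the map $T(x,y,z)=(x,z,xz-y)$. It acts on $(y,z)$ by a matrix of trace $x$ and determinant $1$.

**Lemma 1.** *There is $\xi=(x,y,z)\in X$ such that an even power of $T$ sends $\xi$ to $(x,-y,-z)$. If $\Gamma$ is transitive on $Y$, then it is transitive on $X$.*

*Proof.* Take $\lambda\in\mathbb F_{p^2}^*$ of order $p-\varepsilon$, which is a multiple of $4$. Put $x=\lambda+\lambda^{-1}\in\mathbb F_p$. If $x\neq0$, the nondegenerate binary form $y^2-xyz+z^2$ represents $-x^2$, which gives $\xi$. If $x=0$, then $p=5$ and we take $\xi=(0,1,2)$. In both cases $T^{(p-\varepsilon)/2}$ acts on $(y,z)$ as $-1$.

If $\Gamma$ is transitive on $Y$, then $\mathfrak V$ permutes the $\Gamma$-orbits in $X$ transitively. Their common stabiliser is nontrivial and is normalised by the coordinate permutations. So it is all of $\mathfrak V$. ∎

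We recall a standard dictionary (see [C1, §§2, 5]). Let $F_2$ be free on $\alpha,\beta$. Every element of $X$ equals $(\operatorname{tr}\rho(\alpha),\operatorname{tr}\rho(\beta),\operatorname{tr}\rho(\alpha\beta))$ for an absolutely irreducible $\rho:F_2\to G$, unique up to $\mathrm{GL}_2(\mathbb F_p)$-conjugacy. The group $\mathfrak V$ acts by twisting $\rho$ with characters $F_2\to\{\pm1\}$. The group $\mathrm{Out}(F_2)=\mathrm{GL}_2(\mathbb Z)$ acts on trace triples with image $\Gamma$, and $T$ is induced by a Dehn twist.

The commutator $\rho([\alpha,\beta])$ has trace $-2$. It is not $-1$, since the triple is nonzero, so it has order $2p$. Two distinct Sylow $p$-subgroups generate $G$, so irreducibility implies that $\rho$ is surjective.

Let $K=\overline{\mathbb Q}(t)$, and consider the elliptic curve
$$E:\ y^2=x^3+tx+t,\qquad j(E)=\frac{6912\,t}{4t+27},$$
with origin $O$. (In §§4–5, the letters $x,y$ are Weierstrass coordinates.) It is smooth over $S=\mathbb A^1\setminus\{0,-27/4\}$.

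Identify $F_2$ with the fundamental group of a punctured fibre. Each $\rho\in X$ then gives a connected $G$-cover $C\to E_{\overline K}$, branched only at $O$, with ramification index $2p$. The group $\mathrm{Gal}(\overline K/K)$ acts on $X$ and $Y$. Its image is that of the topological monodromy $\pi_1(S(\mathbb C))\to\mathrm{SL}_2(\mathbb Z)$. In particular, **every $\Gamma$-orbit is Galois stable**.

Let $k$ be an algebraic closure of $k_0=\overline{\mathbb F}_p(t)$. Embed $\overline K$ in an algebraic closure of the fraction field of the Witt vectors of $k$, sending $t$ to a lift of $t$. This gives a valuation on $\overline K$ with residue field $k$. It extends a Gauss valuation on $K$ with residue field $k_0$. The curve $E$ has good reduction $\overline E$.

Let $P\subset D\subset\mathrm{Gal}(\overline K/K)$ be the inertia and decomposition groups. Then $D/P=\mathrm{Gal}(k_0^{\rm sep}/k_0)$. The group $P$ is pro-$p$, because the value group of $K$ is divisible.

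## 3. Covers of the affine line

Let $W\to\mathbb P^1_k$ be a connected Galois cover, étale over $\mathbb A^1$, whose group is a nontrivial subgroup of $G$. The affine line has no nontrivial tame covers. So the group is generated by elements of order $p$, and hence has order $p$ or equals $G$. Also, the inertia group at infinity has order divisible by $p$. Let $\sigma>0$ be its wild ramification jump in the upper numbering.

**Lemma 2.** *If the group is $G$ and $\sigma\le2$, then $\sigma=1+1/m$ and the inertia group at infinity is a Borel subgroup.*

*Proof.* Let $\tau$ be the coordinate on $\mathbb A^1$, and let $R$ be the coordinate ring of its preimage. Let $L$ be the completion of $k(W)$ at a point above infinity. Write $\deg$ for minus the valuation on $L$, normalised by $\deg\tau=1$.

Choose a basis $e_1,e_2$ of $\mathbb F_p^2$ in which the inertia group is $I=U\rtimes I_0$ as follows. The group $U$ is generated by the map fixing $e_1$ and sending $e_2$ to $e_2+e_1$. The group $I_0$ acts on $e_1$ and $e_2$ by characters $\chi$ and $\chi^{-1}$.

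The extension $L^U/k((1/\tau))$ is tame. Its $\chi$-eigenspace is $\tau^r k((1/\tau))$, where
$$r=-\frac{i}{p-1}\quad\text{for some } 1\le i\le p-1.$$
Choose an Artin–Schreier generator $\zeta$ of $L/L^U$ such that the generator of $U$ sends $\zeta$ to $\zeta+1$ and $\deg(\zeta^p-\zeta)$ takes its minimal value, which is $\sigma$. The projector to the $\chi^{-2}$-eigenspace of $I_0$ has coefficients in $\mathbb F_p$ and preserves both properties. So we may take $\zeta$ in that eigenspace. Then
$$\sigma\equiv-2r\pmod{\mathbb Z}. \tag{3}$$

Let $\mathcal F=\mathrm{Hom}_G(\mathbb F_p^2,R)$. For $v\in\mathcal F$ put $g=v(e_1)$, $f=v(e_2)$ and $h=f-g\zeta$. By étale descent, $\mathcal F$ is a free $k[\tau]$-module of rank two, and the determinant
$$fg'-f'g=hg'-h'g$$
identifies $\wedge^2\mathcal F$ with $k[\tau]$. The coordinates $(g,h)$ give an isomorphism
$$\mathcal F\otimes k((1/\tau))=\mathrm{Hom}_I(\mathbb F_p^2,L)\cong\tau^rk((1/\tau))\oplus\tau^{-r}k((1/\tau)).$$
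Hence the conditions
$$\deg g\le r,\qquad \deg h\le-1-r$$
extend $\mathcal F$ to a vector bundle of rank $2$ and degree $-1$ on $\mathbb P^1$. By Riemann–Roch, it has a nonzero section $v$.

For this section consider
$$w=fg^p-f^pg=-g^{p+1}(\zeta^p-\zeta)+hg^p-h^pg .$$
It is $G$-invariant, so it lies in $k[\tau]$. The representation $\mathbb F_p^2$ is irreducible, so $v$ is injective. Thus $f,g$ are linearly independent over $\mathbb F_p$, and $w\neq0$.

Since $\deg g<0$ and $\deg h\le0$, the last two terms of $w$ have negative degree. Therefore
$$0\le\deg w\le(p+1)r+\sigma,$$
that is, $\sigma\ge i(p+1)/(p-1)$. As $\sigma\le2$, this forces $i=1$. Now (3) gives $\sigma=1+1/m$. Also $\chi$ has order $p-1$, so $I$ is a Borel subgroup. ∎

## 4. The stable reduction

Fix $\rho\in X$, with cover $C\to E_{\overline K}$. Take the stable model of $C$ marked by its ramification points. Let $\overline C$ be its special fibre, and let $\overline Q$ be the special fibre of its quotient by $G$.

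The curve $\overline Q$ consists of $\overline E$ with trees of projective lines attached. We root it at $\overline E$. A *tail* is a component other than $\overline E$ that has no children. All other components are *interior*. The point $O$ specialises to a smooth point of $\overline Q$, called the *marked point*.

Since $p$ divides the ramification index, the cover has bad reduction. Since $p^2\nmid|G|$, the following facts apply. They are due to Raynaud [R], Henrio [H] and Wewers, and are collected in [W, §§1.1–1.3]; see also [O, §2.3].

**(F1)** The marked point lies on an interior component. A component of $\overline C$ above a tail is a separable Galois cover of the tail, wildly ramified above the node and étale elsewhere.

**(F2)** A component $W$ above an interior component $V$ has inertia group $U$ of order $p$. The map $W\to V$ factors as $W\to Z\to V$. The first map is purely inseparable of degree $p$. The second is Galois with group $\mathrm{Stab}_G(W)/U$, of order prime to $p$, and is étale away from the nodes and the marked point.

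**(F3)** The curve $Z$ carries a nonzero meromorphic differential $\omega_V$, which is logarithmic or exact. It is an eigenvector of $\mathrm{Stab}_G(W)/U$, for the character by which this group acts on $U$. For $\xi\in V$, choose $\tilde\xi\in Z$ above $\xi$, with ramification index $n_\xi$, and put
$$\sigma_V(\xi)=(\operatorname{ord}_{\tilde\xi}\omega_V+1)/n_\xi.$$
Then:

* $\sigma_V(\xi)=1$ at unmarked smooth points of $\overline Q$;
* if $\xi$ is the marked point, then $\sigma_V(\xi)=0$ and $\omega_V$ is logarithmic;
* if $V$ meets an interior component $V'$ at $\xi$, then $\sigma_V(\xi)+\sigma_{V'}(\xi)=0$;
* if $V$ meets a tail at $\xi$, then $\sigma_V(\xi)$ is the jump $\sigma$ of the cover of that tail.

In $G$, the normaliser of $U$ acts on $U$ through the squares in $\mathbb F_p^*$. Hence $\omega_V^{\otimes m}$ descends to an $m$-fold differential $\Phi_V$ on $V$, and
$$\operatorname{ord}_\xi\Phi_V=m(\sigma_V(\xi)-1),\qquad \sum_{\xi\in V}(\sigma_V(\xi)-1)=2g(V)-2. \tag{4}$$

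**Lemma 3.** *Write $\Phi_V=u\,\theta^{\otimes m}$, with $u$ a function and $\theta$ a meromorphic differential on $V$. Then $u^{-2}\theta$ has zero residue at every point where $\theta$ is regular.*

*Proof.* On $Z$ we have $\omega_V=w\theta$ with $w^m=u$. So $\omega_V=w^p\,u^{-2}\theta$. The Cartier operator $\mathcal C$ satisfies $\mathcal C\omega_V=c\,\omega_V$ with $c\in\{0,1\}$. Hence $\mathcal C(u^{-2}\theta)=c\,\theta$. Now use $\operatorname{Res}\eta=(\operatorname{Res}\mathcal C\eta)^p$. ∎

On $\overline E$, let $\theta=dx/2y$, and let $\partial=2y\,d/dx$ be the dual derivation.

**Proposition 4.** *The curve $\overline Q$ consists of $\overline E$ and $m$ tails, attached at the points of a set $\Sigma(\rho)\subset\overline E(k)\setminus\{O\}$. The cover of each tail has group $G$ and jump $1+1/m$. There are a function $u$ on $\overline E$ with divisor $\Sigma(\rho)-m(O)$ and an element $B(\rho)\in k$ such that*
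$$\partial^2u=\bigl(m(m+1)x+B(\rho)\bigr)u. \tag{5}$$
*The assignment $\rho\mapsto B(\rho)$ induces a $D$-equivariant map $Y\to k$.*

*Proof.* For a component $V\ne\overline E$, let $s(V)$ be the value of $\sigma$ on the parent of $V$, at the node joining the parent to $V$.

*Step 1: unmarked branches.* Suppose that neither $V$ nor any of its descendants contains the marked point. We claim that $s(V)>1$.

For a tail with group $G$, this follows from Lemma 2. For a tail with group of order $p$, the jump is a positive integer. Jump $1$ would give a rational component of $\overline C$ with only one special point, contrary to stability. For interior $V$, (4) gives
$$s(V)-1=\sum_{V'\text{ child of }V}(s(V')-1), \tag{6}$$
and the claim follows by induction.

*Step 2: the marked point lies on $\overline E$.* Suppose that it lies on $V\neq\overline E$. By (F1), $V$ has a child. By (4) and Step 1,
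$$s(V)=\sum_{V'\text{ child of }V}(s(V')-1)>0.$$
So $\sigma_V$ is negative at the node joining $V$ to its parent, and $\omega_V$ has a pole of order at least two. This is impossible, because $\omega_V$ is logarithmic.

Now (4) on $\overline E$ gives
$$\sum_{V\text{ child of }\overline E}(s(V)-1)=1. \tag{7}$$
With (6), this shows that $1<s(V)\le2$ for every $V\ne\overline E$.

*Step 3: $\overline E$ is the only interior component.* Suppose that $V$ is another, with $r\ge1$ children. If $r=1$, then $Z\to V$ is tame with at most two branch points. So $W$ is rational with only two special points, contrary to stability. Thus $r\geq2$.

Choose a coordinate $\tau$ on $V$ with the parent attached at infinity, and write $\Phi_V=u\,d\tau^{\otimes m}$. By (4) and (6), $u$ is a polynomial with exactly $r$ distinct roots, of degree $a=m(s(V)-1)\le m$.

The function $u^{-2}$ has poles of order at most $p-1$. By Lemma 3 it has no residues. Integrating its partial fraction expansion gives a rational function $\varphi$ with
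$$\varphi'=u^{-2},\qquad\varphi(\infty)=0,\qquad\deg\varphi=2a-r<p.$$
The order of vanishing of $\varphi$ at infinity is positive and less than $p$. Since $\varphi'$ vanishes there to order $2a$, that order is $2a-1$. Hence $2a-1\le2a-r$, a contradiction.

*Step 4: the tails.* Suppose that a tail has group of order $p$. Its jump is then $2$, so by (7) it is the only tail. Each component above it is totally ramified over the node, so it meets just one component above $\overline E$. Since $\overline C$ is connected, there is only one component above $\overline E$. Its inertia group is then a normal subgroup of $G$ of order $p$, which is impossible.

So every tail has group $G$. By Lemma 2 its jump is $1+1/m$, and by (7) there are exactly $m$ tails.

*Step 5: the differential equation.* Write $\Phi_{\overline E}=u\,\theta^{\otimes m}$. By (4), $u$ has divisor $\Sigma(\rho)-m(O)$. At a simple zero of $u$ we can use $u$ as a local parameter, and we find
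$$\operatorname{Res}(u^{-2}\theta)=-\partial^2u/(\partial u)^3. \tag{8}$$
By Lemma 3, $\partial^2u/u$ is therefore regular away from $O$. Its leading term at $O$ is $m(m+1)x$. This proves (5).

*Step 6: equivariance.* The set $\Sigma(\rho)$ determines $u$ up to a scalar, so it determines $B(\rho)$.

Let $\mathcal N$ be the normalisation in $C$ of the smooth model of $E$. By Zariski's connectedness theorem, the points of $\mathcal N$ above $\xi\in\overline E(k)$ correspond to the connected components of the fibre of $\overline C\to\overline E$ over $\xi$. For $\xi\neq O$, there is one such point if $\xi\in\Sigma(\rho)$, and there are $|G|/p$ otherwise. This intrinsic description shows that $\Sigma$ is $D$-equivariant.

Finally, $\rho$ and its quadratic twists become isomorphic after pullback along multiplication by $2$. That map is étale on the smooth model, and normalisation commutes with étale base change. So twisting does not change $\Sigma(\rho)$. ∎

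## 5. The Lamé polynomial in characteristic $p$

Let $f=x^3+ax+b$. On the curve $y^2=f(x)$, let $\partial$ be the derivation with $\partial x=2y$ and $\partial y=f'(x)$. Put
$$\mathcal L=\partial^2-m(m+1)x.$$
If a polynomial $v$ in $x,y$ has a pole of order $j$ at $O$, then
$$\mathcal Lv=(j-m)(j+m+1)\,xv+(\text{terms with a pole of order}<j+2). \tag{9}$$
The coefficient is nonzero modulo $p$ for $0\le j<m$. So a nonzero solution of $\mathcal Lu=Bu$ in the Riemann–Roch space $L(m(O))$ has a pole of order exactly $m$. Such a solution is therefore unique up to a scalar, and it has parity $(-1)^m$ under $y\mapsto-y$.

Let $e\in\{0,1\}$ be congruent to $m$ modulo $2$, so that $m=3e+2(d-1)$. Any such solution lies in the $d$-dimensional space
$$\mathcal V=\{y^ew(x):\ \deg w\le d-1\}.$$
By (9), $\mathcal L$ preserves $\mathcal V$. Define
$$\Lambda(a,b,B)=\det(B-\mathcal L\mid\mathcal V)\in\mathbb F_p[a,b,B].$$
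This polynomial is monic of degree $d$ in $B$. It is weighted homogeneous when $a,b,B$ have weights $2,3,1$. By Proposition 4,
$$\Lambda(t,t,B(\rho))=0\qquad\text{for all }\rho\in X. \tag{10}$$

**Proposition 5.** *The polynomial $\Lambda(t,t,B)$ is irreducible over $k_0$. Its specialisation at $t=-27/4$ has distinct roots.*

*Proof.* We work over $\overline{\mathbb F}_p$. We first show that the surface $\Lambda=0$ in $\mathbb A^3$ is smooth away from the origin. Since $\Lambda(0,0,B)=B^d$, we may assume that $(a,b)\ne(0,0)$.

*The nodal case.* Suppose that $f=s^2(s+3c)$, with $s=x-c$ and $c\ne0$. If $e=0$, use the basis $s^j$ of $\mathcal V$, with $0\le j\le m/2$. If $e=1$, use the basis $ys^{j-1}$, with $1\le j\le(m-1)/2$. We have
$$\partial^2w=4fw''+2f'w',\qquad \partial^2(yw)=y\,(4fw''+6f'w'+2f''w).$$
So $\mathcal L$ is triangular, with diagonal entries $c\,(12j^2-m(m+1))$. These are distinct modulo $p$. This proves smoothness at such points. It also proves the second assertion.

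*The smooth case.* Suppose that $f$ is squarefree and $\Lambda(a,b,B)=0$. Let $u=y^ew$ be the eigenfunction, with $w$ monic of degree $d-1$.

All zeros of $u$ are simple. Indeed, at a zero of order $j$ with $2\le j\le m$, the function $\partial^2u$ would have order exactly $j-2$, contradicting $\mathcal Lu=Bu$. So $w$ is squarefree and coprime to $f$.

Let $\mathfrak D$ be the divisor of zeros of $yu^2$. It has degree $2m+3$, and its multiplicities are at most $3<p$. Let $\mathfrak D^+$ be obtained by adding one to each nonzero multiplicity.

Let $\mathcal R$ be the space of differentials with poles bounded by $\mathfrak D^+$ and with all residues zero. By Riemann–Roch and the residue theorem, $\dim\mathcal R=2m+4$. The subspace $\{dg:g\in L(\mathfrak D)\}$ has dimension $2m+2$, because the only $p$-th powers in $L(\mathfrak D)$ are constants. So it has codimension $2$.

Let $\Omega\subset\mathcal R$ consist of the forms vanishing at $O$ to order at least $2m=p-1$. Suppose that $g\in L(\mathfrak D)$, $g(O)=0$ and $dg\in\Omega$. Then $g$ lies in $L(\mathfrak D-p(O))$, which has dimension $2$. Therefore
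$$\dim\Omega\le4. \tag{11}$$

Now suppose that $(a,b,B)$ is a singular point, and let $\delta^2=0$. Then $\Lambda$ vanishes at $(a+\delta a_1,\,b+\delta b_1,\,B+\delta B_1)$ for every $(a_1,b_1,B_1)$. The operator $B-\mathcal L$ has corank one on $\mathcal V$. So a suitable column of the adjugate of the deformed operator is a deformed eigenfunction, which we normalise to be monic.

We may also substitute $x+\delta c$ for $x$. We obtain deformations
$$f_\delta=f+\delta f_1,\qquad w_\delta=w+\delta w_1,$$
depending linearly on $(a_1,b_1,B_1,c)$, with
$$f_1=a_1x+b_1+cf',\qquad \deg w_1<\deg w.$$
Introduce a fifth parameter $\gamma$. The coefficient of $\delta$ in $(1+\delta\gamma)\,dx/(2f_\delta^{\,e+1/2}w_\delta^2)$ is
$$\eta=\Bigl(\gamma-\bigl(e+\tfrac12\bigr)\frac{f_1}f-2\frac{w_1}w\Bigr)\frac{dx}{2yu^2}.$$

We claim that $\eta\in\Omega$. The formula shows that its poles are bounded by $\mathfrak D^+$ and that it vanishes to order at least $2m$ at $O$. It is odd under $y\mapsto-y$, so it has no residue at the zeros of $y$. At the zeros of $w$, the function $x$ is a local coordinate. There the deformed differential equation and (8) show that the deformed form has zero residue. Hence so does $\eta$, which proves the claim.

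The linear map $(a_1,b_1,B_1,c,\gamma)\mapsto\eta$ is injective. Indeed, if $\eta=0$, then uniqueness of partial fractions gives $\gamma=0$ and $f_1=w_1=0$. So $a_1=b_1=c=0$, and the deformed equation reduces to $B_1u=0$.

Thus $\dim\Omega\ge5$, contradicting (11). This proves smoothness.

*Irreducibility.* Two nonconstant factors of $\Lambda$ would be weighted homogeneous, so both would vanish at the origin. Their common zero set would have dimension at least one and would consist of singular points. So $\Lambda$ is irreducible.

By Gauss's lemma, $\Lambda$ is irreducible over $\overline{\mathbb F}_p(a,b)=k_0(\lambda)$, where $a=\lambda^2t$ and $b=\lambda^3t$. The identity $\Lambda(a,b,\lambda B)=\lambda^d\Lambda(t,t,B)$ finishes the proof. ∎

## 6. Proof of Theorem A

The set $\mathcal M(2)$ consists of $(1,1,1)$ and its three images under the $R_i$. The set $\mathcal M(3)$ is $\{\pm1\}^3$, on which $R_i$ changes the $i$-th sign. This settles $p=2$ and $p=3$.

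Let $p\ge5$, and let $\mathcal O$ be a $\Gamma$-orbit in $Y$. It is stable under $D$. By Proposition 4 and (10), $B$ maps $\mathcal O$ equivariantly to the set of roots of $\Lambda(t,t,B)$. By Proposition 5, there are $d$ distinct roots and $D$ permutes them transitively. So all fibres of this map have the same size, and
$$d\mid|\mathcal O|.$$

By Chen's theorem [C1, M1], every $\Gamma$-orbit in $X$ has size divisible by $p$. Hence $p\mid|\mathcal O|$. (Proposition 6 below gives an independent proof of this.)

Since $0<d<p$, we conclude that $pd$ divides $|\mathcal O|$. But $|Y|=pd$, so $\mathcal O=Y$. Lemma 1 completes the proof. ∎

We record two consequences for $p\geq5$. First, the fibres of $B$ on $Y$ have exactly $p$ elements. Second, $\mathrm{SL}_2(\mathbb Z)$ is already transitive on $X$, because the orientation-reversing exchange $\alpha\leftrightarrow\beta$ fixes $(3,3,3)$.

## 7. The action of inertia

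**Proposition 6.** *The group $P$ has no fixed point on $Y$. So every $P$-orbit in $Y$ has size divisible by $p$.*

*Proof.* Suppose that $P$ fixes an element of $Y$. This element corresponds to eight isomorphism classes of $G$-covers: there are four triples, each with two $G$-conjugacy classes of representations. The pro-$p$ group $P$ fixes one of these classes, say that of $C\to E$.

The automorphism group of this $G$-cover is $\{\pm1\}$, and $H^2(P,\pm1)=0$. So the $G$-cover descends to $K'=\overline K^P$, whose residue field is $k'=k_0^{\rm sep}$.

Thus $P$ acts $k$-linearly on $\overline C$, through a finite $p$-group. This action commutes with $G$ and is trivial on $\overline E$. We claim that it is trivial on $\overline C$.

*Components above $\overline E$.* By Lemma 2 and Proposition 4, the stabiliser of such a component $W$ is a Borel subgroup. So these components have distinct inertia groups, and $P$ preserves each of them. By (F2), the automorphisms of $W$ over $\overline E$ form a group of order $p-1$. Hence $P$ acts trivially on $W$.

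*Components above the tails.* Such a component has $p+1$ nodes, all fixed by $P$. At each node the inertia group in $G$ has order $p(p-1)$ and lower jump $p+1$. By Riemann–Hurwitz, the genus $g$ of the component satisfies
$$2g-2=p^2-p-2.$$
An automorphism of order $p$ with $p+1$ fixed points would force
$$2g-2\ge-2p+2(p-1)(p+1),$$
which is larger. So $P$ acts trivially here too, and the claim holds.

All components of $\overline C$ have positive genus, so $\overline C$ is also the stable reduction of the unmarked curve $C$. Since $P$ acts trivially on $\overline C$, it acts unipotently on $\mathrm{Jac}(C)[3]$. As $p\neq3$, it acts trivially.

A curve of genus at least two whose Jacobian has rational $3$-torsion has stable reduction ([SGA7, IX 4.7], [DM]). We apply this over a finitely generated, hence discretely valued, subfield of $K'$. It follows that $C$ has a stable model over the valuation ring of $K'$.

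Consequently the smooth curve $W$, the action of its stabiliser, and the map $W\to\overline E$ are defined over $k'$. The quotient $W_0$ of $W$ by its stabiliser is a smooth $k'$-curve, and $W_0\to\overline E$ is purely inseparable of degree $p$. So $\overline E\cong W_0^{(p)}$, and $j(\overline E)$ is a $p$-th power in $k'$. This is impossible, since $k'$ is separable over $k_0=\overline{\mathbb F}_p(j(\overline E))$. ∎

The group $P$ acts trivially on $k$, so it preserves the fibres of $B$. These have $p$ elements. Hence **the $P$-orbits in $Y$ are exactly the fibres of $B$**.

The next proposition makes different primes independent of each other.

**Proposition 7.** *Let $H$ be a finite group of order prime to $p$ with a central element of order two. Let $N$ be the kernel of the action of $\mathrm{SL}_2(\mathbb Z)$ on $\mathrm{Hom}(F_2,H)/\text{conjugation}$. Then $N$ is transitive on $\mathcal M(p^l)$ for every $l\ge1$.*

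*Proof.* We use equation (2) throughout. Note that $N$ is normal in $\mathrm{GL}_2(\mathbb Z)$.

*Step 1: $N$ is transitive on $Y$.* Let $\mathfrak o$ be the valuation ring of $\overline{\mathbb Q}$, and put
$$\mathcal S=\operatorname{Spec}\mathfrak o\bigl[t,\,1/(t(4t+27))\bigr].$$
Since $p\nmid|H|$, the finite étale cover of $S$ with fibre $\mathrm{Hom}(F_2,H)/\text{conjugation}$ extends to a finite étale cover of $\mathcal S$. This is Grothendieck's specialisation theorem for covers with group of order prime to $p$ [SGA1, XIII §2].

The group $N$ acts trivially on $Y/N$, so the cover of $S$ with fibre $Y/N$ also extends. In particular, $P$ acts trivially on $Y/N$. Therefore the map $Y\to Y/N$ factors through $B$.

So the special fibre of this cover is dominated by the curve $\Lambda(t,t,B)=0$. By Proposition 5, it is unramified at $t=-27/4$. By the relative Abhyankar lemma [SGA1, XIII §5], the ramification indices along the section $t=-27/4$ are the same on the generic and special fibres. So the generic fibre is also unramified there.

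The discriminant of $E$ has a simple zero at $t=-27/4$, so the local monodromy is a Dehn twist. Thus a Dehn twist acts trivially on $Y/N$. Its conjugates generate $\mathrm{SL}_2(\mathbb Z)$, which is transitive on $Y/N$. Hence $Y/N$ is a point.

*Step 2: $N$ is transitive on $X$.* The group $N$ fixes every character $F_2\to\{\pm1\}$, so it commutes with $\mathfrak V$. By Step 1, $\mathfrak V$ is transitive on $X/N$. The kernel of this action is normalised by $\mathrm{SL}_2(\mathbb Z)$. So either $X/N$ is a point, or $\mathfrak V$ acts on it simply transitively.

Assume the latter. The element $T^2$ commutes with $\mathfrak V$, so it acts on $X/N$ as an element of $\mathfrak V$. There is a point of $X$ with $x=-1$, and $T^3$ fixes it. So $T^6$, and hence $T^2$, acts trivially on $X/N$. This contradicts the first assertion of Lemma 1.

*Step 3: lifting to $p^l$.* Let $l\ge2$. Put $\xi_0=(3,3,3)\in X$ if $p>5$, and $\xi_0=(0,1,2)$ if $p=5$. At $\xi_0$ we have $x,y\neq\pm2$ and $2z-xy\ne0$.

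Let $\Delta$ be the set of solutions modulo $p^l$ above $\xi_0$. By Hensel's lemma, its points are parametrised by arbitrary lifts $(x,y)$ of the first two coordinates. By Step 2, it suffices to show that $\Delta$ lies in one $N$-orbit.

Let $x_0,y_0\in\mathbb Z_p$ be the lifts of the first two coordinates of $\xi_0$ that have the form $\zeta+\zeta^{-1}$ with $\zeta^{p^2-1}=1$. Put $q=|H|(p^2-1)$. Then $p\nmid q$ and $T^q\in N$.

Let $A$ be the matrix by which $T$ acts on $(y,z)$. If $x\not\equiv x_0\pmod{p^2}$, an eigenvalue of $A$ has the form $\zeta(1+p\cdot\text{unit})$. So for each $j\ge1$,
$$A^{qp^{j-1}}\equiv1+p^jc\,(2A-x)\pmod{p^{j+1}},$$
with $c$ a unit. This power changes $y$ by $p^jc\,(2z-xy)$ modulo $p^{j+1}$. Hence the powers of $T^q$ are transitive on the points of $\Delta$ with the given $x$.

The same holds with $x$ and $y$ exchanged. So all points of $\Delta$ with $(x,y)\not\equiv(x_0,y_0)\pmod{p^2}$ lie in one $N$-orbit.

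Let $\xi_1$ be the solution modulo $p^2$ above $\xi_0$ with coordinates $(x_0,y_0)$. If $N$ moves $\xi_1$ to another point above $\xi_0$, we are done. Suppose that it does not.

Then the $N$-orbit $\mathcal O$ of $\xi_1$ maps bijectively onto $X$. Its complement among the solutions modulo $p^2$ above $X$ is a single, larger $N$-orbit. Since $N$ is normal, $\mathcal O$ is $\Gamma$-stable. We derive a contradiction in two cases.

*Case $p\equiv1\pmod4$.* Take the point of $\mathcal O$ above $(2,0,2\sqrt{-1})$. There $(A-1)^2=(x-2)A\equiv0\pmod p$. Since $p\geq5$, this gives
$$A^p\equiv1+p(A-1)\pmod{p^2}.$$
So $T^p$ fixes the point modulo $p$ but moves it modulo $p^2$, a contradiction.

*Case $p\equiv3\pmod4$.* No coordinate of a point of $X$ is zero. We use the argument of Martin [M1]. On $\mathcal O$ we have
$$\frac x{yz}+\frac y{zx}+\frac z{xy}=1.$$
The involution $R_i$ replaces the $i$-th summand by one minus itself. So each summand has sum $|\mathcal O|/2$ over $\mathcal O$. Hence $3|\mathcal O|/2\equiv|\mathcal O|\pmod{p^2}$, and $p^2$ divides $|\mathcal O|=p(p-3)$. This is a contradiction. ∎

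## 8. Proof of Theorem B

We return to equation (1).

*Multiples of 4.* Modulo $4$, the orbit of $(1,1,1)$ consists of $(1,1,1)$ and the permutations of $(2,1,1)$. It does not contain the integer solution $(1,-1,-1)$. So transitivity fails when $4\mid n$.

*The modulus $3^l$.* The group $\Gamma$ is transitive modulo $3$. By Hensel's lemma, the solutions above a given point of $\mathcal M(3)$ are parametrised by $(x,y)$.

The matrix of $T$ now satisfies $A^2=3xA-1$. So for $j\geq1$,
$$A^{4\cdot3^{j-1}}\equiv1-2\cdot3^jxA\pmod{3^{j+1}}.$$
This power fixes $x$ and changes $y$ by $3^j$ times a unit. The same holds with $x$ and $y$ exchanged. So $\Gamma$ is transitive on $\mathcal M(3^l)$.

*The modulus $2\cdot3^l$.* The group $\Gamma_0=\langle R_1,R_2,R_3\rangle$ is transitive on $\mathcal M(3^l)$. It acts on the four points of $\mathcal M(2)$ as the symmetric group $S_4$.

As polynomial maps modulo $3$, the $R_i$ generate $(\mathbb Z/2)^3$. A polynomial map congruent to the identity modulo $3$ has $3$-power order modulo $3^l$. So the image of $\Gamma_0$ modulo $3^l$ has a normal Sylow $3$-subgroup, and cannot have $S_4$ as a quotient.

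The kernel of the action modulo $3^l$ therefore acts on $\mathcal M(2)$ as a nontrivial normal subgroup of $S_4$. Such a subgroup is transitive. So $\Gamma_0$ is transitive on $\mathcal M(2\cdot3^l)$.

*The general case.* Let $4\nmid n$, and suppose that the largest prime factor $p$ of $n$ is at least $5$. Write $n=n'p^l$ with $p\nmid n'$. Take
$$(\xi',\xi'')\in\mathcal M(n')\times\mathcal M(p^l)=\mathcal M(n).$$
By induction, there is a Markoff triple $\mu$ with $\mu\equiv\xi'\pmod{n'}$.

The triple $3\mu$ is the trace triple of a homomorphism $F_2\to\mathrm{SL}_2(\mathbb Z)$. Indeed, $(3,3,3)$ comes from the pair
$$\begin{pmatrix}2&1\\1&1\end{pmatrix},\qquad\begin{pmatrix}2&-1\\-1&1\end{pmatrix},$$
and $\Gamma$ is induced by automorphisms of $F_2$.

Put $H=\mathrm{SL}_2(\mathbb Z/3n')$. Every prime factor of $|H|$ divides $\ell(\ell^2-1)$ for some prime $\ell<p$. Since $p\geq 5$, it follows that $p\nmid|H|$. Also $-1\in H$ is central of order two.

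The group $N$ of Proposition 7 fixes $3\mu$ modulo $3n'$, so it fixes $\mu$ modulo $n'$. It is transitive on $\mathcal M(p^l)$. So some element of $N$ takes $\mu$ to a Markoff triple congruent to $\xi'$ modulo $n'$ and to $\xi''$ modulo $p^l$. ∎

## References

[Ba] A. Baragar, *The Markoff equation and equations of Hurwitz*, Ph.D. thesis, Brown University, 1991.

[BGS] J. Bourgain, A. Gamburd, P. Sarnak, *Strong approximation and Diophantine properties of Markoff triples*, J. Amer. Math. Soc. 39 (2026), 177–204; announced in C. R. Math. 354 (2016), 131–135.

[Br] C. A. Brown, *An almost linear time algorithm testing whether the Markoff graph modulo p is connected*, Res. Number Theory 11 (2025), Article 6.

[BW1] I. Bouw, S. Wewers, *Stable reduction of modular curves*, in Modular Curves and Abelian Varieties, Progr. Math. 224, 2004.

[BW2] I. Bouw, S. Wewers, *Indigenous bundles with nilpotent p-curvature*, Int. Math. Res. Not. (2006).

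[C1] W. Y. Chen, *Nonabelian level structures, Nielsen equivalence, and Markoff triples*, Ann. of Math. 199 (2024).

[C2] W. Y. Chen, *Stable reduction and large Nielsen orbits on generalized Markoff surfaces*, arXiv:2610.16407.

[DM] P. Deligne, D. Mumford, *The irreducibility of the space of curves of given genus*, Publ. Math. IHÉS 36 (1969).

[EFLMT] J. Eddy, E. Fuchs, M. Litman, D. Martin, N. Tripeny, *Connectivity of Markoff mod-p graphs and maximal divisors*, Proc. London Math. Soc. (2025).

[EGMP] A. Eremenko, A. Gabrielov, G. Mondello, D. Panov, *Moduli spaces for Lamé functions and Abelian integrals of the second kind*, arXiv:2006.16837.

[H] Y. Henrio, *Arbres de Hurwitz et automorphismes d'ordre p des disques et des couronnes p-adiques formels*, arXiv:math/0011098.

[Ja] S. U. Jang, *Residual transitivity implies minimality for Markoff surfaces over p-adic integers, by means of p-adic flows*, arXiv:2502.18976.

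[Ji] M. Jiang, *An explicit uniform connectivity bound for generalized Markoff graphs*, arXiv:2611.24452.

[KMSV] S. V. Konyagin, S. V. Makarychev, I. E. Shparlinski, I. V. Vyugin, *On the structure of graphs of Markoff triples*, Quart. J. Math. 71 (2020).

[KN] N. Kingsbury-Neuschotz, *Strong approximation for the relative character variety of the four-times punctured sphere*, arXiv:2603.04096.

[KSV] S. V. Konyagin, I. E. Shparlinski, I. V. Vyugin, *Polynomial equations in subgroups and applications*, arXiv preprint, 2020.

[M1] D. E. Martin, *A new proof of Chen's theorem for Markoff graphs*, Invent. Math. (2025).

[M2] D. E. Martin, *Markoff triples and Nielsen equivalence in $\mathrm{SL}_2(\mathbb F_p)$*, arXiv:2510.07577.

[Mo] S. Mochizuki, *A theory of ordinary p-adic curves*, Publ. RIMS 32 (1996).

[MP] C. Meiri, D. Puder, with an appendix by D. Carmon, *The Markoff group of transformations in prime and composite moduli*, Duke Math. J. 167 (2018); arXiv:1702.08358.

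[O] A. Obus, *Vanishing cycles and wild monodromy*, Int. Math. Res. Not. (2012); arXiv:0910.0676.

[R] M. Raynaud, *Spécialisation des revêtements en caractéristique p > 0*, Ann. Sci. École Norm. Sup. 32 (1999).

[SGA1] A. Grothendieck, *Revêtements étales et groupe fondamental*, Lecture Notes in Math. 224.

[SGA7] A. Grothendieck, *Groupes de monodromie en géométrie algébrique I*, Lecture Notes in Math. 288.

[W] S. Wewers, *Three point covers with bad reduction*, J. Amer. Math. Soc. 16 (2003); arXiv:math/0205026.
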